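# Uniform log-Sobolev inequalities for Coulomb gases in every dimension, at every temperature, and up to the phase transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the confined mean-field Coulomb gas on $\mathbb R^d$ satisfies a logarithmic Sobolev inequality with a constant independent of the number of particles. This holds for every $d\ge2$, at every temperature, and for non-convex confinements. It also holds for all sub-Coulomb Riesz and logarithmic gases. When a smooth interaction of either sign is added, the inequality is uniform if and only if the McKean–Vlasov equation has exactly one stationary state and that state is nondegenerate. For the full Riesz range $0\le s<d$ we prove approximate tensorization of entropy at every temperature.

## 1. Introduction

### Setting

Fix $d\ge2$, $0\le s<d$ and $\beta>0$. Let $g(z)=|z|^{-s}/s$ if $s>0$, and $g(z)=-\log|z|$ if $s=0$. The Coulomb case is $s=d-2$. We assume:

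**(V)** $V\in C^2(\mathbb R^d)$ has bounded Hessian, and $x\cdot\nabla V(x)\ge c|x|^2-C$ for some $c>0$.

**(W)** $W=W_+-W_-$, where $W_\pm\in C_b^2(\mathbb R^d\times\mathbb R^d)$ are symmetric positive semidefinite kernels.

For example, (W) holds for every even $W(x-y)$ with $\int(1+|\xi|^2)\,d|\widehat W|(\xi)<\infty$. Put $\mathcal K(x,y)=\beta g(x-y)+W(x,y)$ and
$$\mathcal H=\sum_{i=1}^NV(x_i)+\frac1N\sum_{i<j}\mathcal K(x_i,x_j),\qquad P_N\propto e^{-\mathcal H}dx .$$
The temperature is absorbed into $V,\beta,W$. The measure $P_N$ is reversible for $dX=-\nabla\mathcal H\,dt+\sqrt2\,dB$, understood as the diffusion with Dirichlet form $\int|\nabla f|^2dP_N$. The corresponding McKean–Vlasov equation is
$$dX_t=-\nabla V(X_t)\,dt-\int\nabla_x\mathcal K(X_t,y)\,\mu_t(dy)\,dt+\sqrt2\,dB_t,\qquad \mu_t=\mathrm{Law}(X_t).\tag{1.1}$$

A *stationary state* is a probability density $\mu$ with finite second moment such that $\mu\propto\exp(-V-\int\mathcal K(\cdot,y)\mu(dy))$. It is *nondegenerate* if the Hessian of the free energy has no kernel. Explicitly, there is no nonzero $\chi\in L^2(\mu)$ with $\mu(\chi)=0$ for which $\chi+\int\mathcal K(\cdot,y)\chi(y)\mu(dy)$ is constant.

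Let $C_{LS}(P)$ be the best constant in the log-Sobolev inequality (LSI)
$$\mathrm{Ent}_P(f^2)\le C\int|\nabla f|^2dP,\qquad f\in C_b^1 .$$
Test functions need not be symmetric. We write $E_i,\mathrm{Var}_i,\mathrm{Ent}_i$ for expectation, variance and entropy in $x_i$ given the other particles, and $H(\cdot|\cdot)$ for relative entropy.

### Previous results

Huang and Wang [HW] prove exponential ergodicity for McKean–Vlasov equations with small forces of size $|x|^{-\alpha}$, $\alpha<1$, not necessarily of gradient type. This excludes the Coulomb force $|x|^{1-d}$. They also show by an example that large interactions can cause a phase transition.

For gradient systems, a uniform LSI gives exponential ergodicity at a rate independent of $N$. Rosenzweig and Serfaty [RS] proved it for ordered particles in dimension one, and call the higher-dimensional Riesz case a well-known open problem. The best results we know of are these.

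- Rosenzweig [R] proved the uniform LSI for $d=2$, $s=0$, $W=0$ and isotropic quadratic $V$, at every temperature. The proof uses planar and complex-analytic tools.
- Becker and Menegaki [BM] proved a uniform Poincaré inequality for Coulomb gases in $d\ge3$, with quadratic $V$ and small coupling.
- Guillin, Liu, Nectoux and Wu [GLNW] proved the uniform LSI for the Coulomb gas on $\mathbb T^3$ at small coupling, with extensions to $\mathbb T^2$ and to $s\le1$. They explain why comparison with a product measure fails for $d\ge4$, where $g\notin L^2_{\rm loc}$.

The paper [R] also announces work with Delgadino and Gvalani removing the smallness condition from the Poincaré inequality, and a program on LSIs in the Hilbert–Schmidt range $s<d/2$.

For regular interactions, uniform LSIs are known for flat-convex energies [Wa, CNZ] and under a free energy criterion [BBD]. Their equivalence with the absence of phase transitions was proposed in [DGPS], and Monmarché [Mo] proved a form of this equivalence for a class of models. To our knowledge, none of these results covers the Coulomb singularity.

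### New results

**Theorem 1.** *Let $0\le s\le d-2$ and assume (V) and (W).*

1. *If $W_-=0$, in particular for the pure Coulomb gas, then $\sup_{N\ge2}C_{LS}(P_N)<\infty$ for every $\beta>0$.*
2. *In general, if there is exactly one stationary state and it is nondegenerate, then $\sup_{N\ge2}C_{LS}(P_N)<\infty$. Otherwise $C_{LS}(P_N)\to\infty$.*

**Theorem 2.** *Let $0\le s<d$ and $\beta>0$, and assume (V) and (W) with $W_-=0$. There are $C,N_0$ such that, for $N\ge N_0$ and bounded $f\ge0$,*
$$\mathrm{Ent}_{P_N}f\le C\sum_iE\,\mathrm{Ent}_if .$$

**Corollary 3.** *In the setting of Theorem 1, suppose that the stationary state $\mu_*$ is unique and nondegenerate. Let $F_t$ be the law of the particle system, with $F_0$ exchangeable and $H(F_0|P_N)\le NH_0$. Let $F_t^1$ be its first marginal. There are $C,\lambda>0$ and $\varepsilon_N\to0$, independent of $t$ and $F_0$, such that*
$$H(F_t|P_N)\le e^{-\lambda t}H(F_0|P_N),\qquad \|F^1_t-\mu_*\|_{TV}\le C\sqrt{H_0}\,e^{-\lambda t/2}+\varepsilon_N .$$
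*Every weak limit point $\mu_t$ of $F_t^1$ as $N\to\infty$ satisfies $H(\mu_t|\mu_*)\le CH_0e^{-\lambda t}$.*

The last bound applies to every solution of (1.1) obtained as such a mean-field limit. The hypothesis on $F_0$ holds for i.i.d. data with finite entropy, energy and second moment. We do not obtain the gradient LSI for $d-2<s<d$.

### Method

Section 2 proves a one-sided pointwise bound on pair correlations, uniformly under conditioning, and deduces Theorem 2. It uses Oppenheim's trickle-down argument [O] and the local-to-global scheme for entropy of [CGM, CLV]. Positive definiteness was used earlier to obtain Glauber spectral gaps in [KKO].

Section 3 bounds the sum of the conditional entropies by the Dirichlet form. It starts from the ground-state transform, as in [BM]. The main new estimate is collective: it exchanges the fluctuations of two particles and integrates by parts between nearest neighbours.

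Section 4 treats $W_-$ through finitely many modes, an idea taken from [BBD].

We use three standard facts [BGL]. The first is the Holley–Stroock bounded perturbation lemma. The second is Rothaus' lemma:
$$\mathrm{Ent}(f^2)\le\mathrm{Ent}((f-Ef)^2)+2\,\mathrm{Var}f.$$
The third is Herbst's bound combined with the entropy inequality: if $P$ satisfies an LSI and $Y$ is a Lipschitz map into $\mathbb R^p$, then
$$P\big(f^2|Y-P(Y)|^2\big)\le C\,\mathrm{Ent}_P(f^2)+CP(f^2)\le C'P(|\nabla f|^2+f^2).\tag{1.2}$$
The constants in (1.2) depend only on $C_{LS}(P)$, $p$ and the Lipschitz constant. Throughout, $c$ and $C$ denote positive constants independent of $N$.

## 2. Approximate tensorization

### 2.1 An abstract statement

Let $\nu$ be a probability measure on $\mathbb R^d$ and $w$ a symmetric kernel with values in $[0,\infty]$. Write $w_x=w(x,\cdot)$, and let $\star$ denote composition of kernels with respect to $\nu$. Fix $a>0$, put $K=e^{2a}$, and assume:

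- **(A1)** $\sup_x\nu(w_x)\le a$, and $\omega(L):=\sup_x\nu((w_x-L)_+)\to0$ as $L\to\infty$.
- **(A2)** For each $\eta>0$ there is $C_\eta$ with $w\star w\le\eta w+C_\eta$.
- **(A3)** $\iint w(x,y)\chi(x)\chi(y)\,d\nu\,d\nu\ge-\frac1{4K}\nu(\chi^2)$ for all $\chi\in L^2(\nu)$ with $\nu(\chi)=0$.

For $n\le N$ define
$$P_{n,\Phi}\propto\exp\Big(-\sum_{i\le n}\Phi(x_i)-\frac1N\sum_{i<j\le n}w(x_i,x_j)\Big)\nu^{\otimes n}.$$
Call this measure *admissible* if $\Phi\ge0$ and $\nu(\Phi)\le a(2-n/N)$.

Conditioning on a particle at $y$ replaces $(n,\Phi)$ by $(n-1,\Phi+w_y/N)$, so it preserves admissibility. By Jensen's inequality, every one-particle conditional law is at most $Ke^{-\Phi}\nu\le K\nu$. The same then holds for one-particle marginals.

Put $\hat w=N(1-e^{-w/N})$. Since $0\le w-\hat w\le(w-L)_++L^2/N$ for every $L$,
$$\sup_x\nu(w_x-\hat w_x)\to0\qquad(N\to\infty).\tag{2.1}$$

**Proposition 4.** *There are $C,N_0$ such that, for $N\ge N_0$, every admissible $P=P_{N,\Phi}$ and every probability measure $F=fP$ with $f$ bounded satisfy*
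$$C^{-1}\sum_iH(F^i|P^i)\le\mathrm{Ent}_Pf\le C\sum_iE\,\mathrm{Ent}_if .\tag{2.2}$$
*Here $F^i,P^i$ are the marginals. For every $N\ge2$ we also have*
$$\mathrm{Ent}_Pf\le\sum_iE\,\mathrm{Ent}_if+CN^2P(f).\tag{2.3}$$

*Proof.* For an admissible measure, write $\rho$ and $\pi$ for its one- and two-particle marginals. Define $q$ by $\pi=(1+q)\,\rho\otimes\rho$.

**Step 1: linear statistics.** We claim that, for large $N$ and $2\le n\le N$,
$$\mathrm{Cov}(\chi(x_1),\chi(x_2))\le\theta_n\mathrm{Var}_\rho\chi,\qquad\theta_n=\frac1{2N+2-n}.$$
Let $T\chi(x_1)=E[\chi(x_2)|x_1]$. This is a self-adjoint Markov operator on $L^2(\rho)$.

For $n=2$, let $\sigma\propto e^{-\Phi}\nu$. Then $\pi\propto(1-\hat w/N)\,\sigma\otimes\sigma$, and $d\rho/d\sigma=1+O(1/N)$ uniformly. Suppose $\sigma(\chi)=0$. Apply (A3) to $\chi\,d\sigma/d\nu$, and bound $w-\hat w$ by (2.1) and the Schur test. This gives
$$\langle\chi,T\chi\rangle_\rho\le\frac{1/4+o(1)}N\,\sigma(\chi^2)\le\frac{\rho(\chi^2)}{2N}.$$
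These $\chi$ form a subspace of codimension one, so the min-max principle gives the claim.

For $n\ge3$, condition on $x_3$ and use the claim for $n-1$, with $\theta=\theta_{n-1}$. We obtain $T\le\theta+(1-\theta)T^2$. Every spectral value $t$ of $T$ therefore satisfies
$$(1-t)\big(\theta-(1-\theta)t\big)\ge0 .$$
So $t=1$ or $t\le\theta/(1-\theta)=\theta_n$. The isolated eigenvalue $1$ is simple, because $T\chi=\chi$ forces $\chi(x_1)=\chi(x_2)$ almost surely and $\pi$ is equivalent to $\nu\otimes\nu$. This proves the claim. Consequently, for every admissible measure,
$$\mathrm{Var}\Big(\sum_{i\le n}\chi(x_i)\Big)\le2N\rho(\chi^2).\tag{2.4}$$

**Step 2: the bound $q\le C/N$.** Let $A_x=\exp(-\frac1N\sum_{j\le n-2}w(x,x_j))$. With expectations under $P_{n-2,\Phi}$, put
$$J(x,y)=\log\frac{E[A_xA_y]}{EA_x\,EA_y}.$$
Then $\pi\propto e^{J-w/N}\sigma\otimes\sigma$, where $\sigma\le K\nu$ is now the one-particle marginal of $P_{n-1,\Phi}$. We prove by induction on $n$ that
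$$N|J|\le w/2+\Lambda\tag{2.5}$$
for all admissible measures, with $\Lambda\ge1$ chosen below.

First we record a consequence of (2.5), valid once $N\ge C(a)\Lambda$. Write $e^{J-w/N}=1+r$. Then $-(2w+\Lambda)\le Nr\le2\Lambda$. Integrating in one variable gives $1+q=(1+r)(1+O(\Lambda/N))$. Hence
$$-2w-C_1\Lambda\le Nq\le C_1\Lambda,\tag{2.6}$$
where $C_1$ depends only on $a$.

For $n=2$ we have $J=0$. Let $n\ge3$ and $w(x,y)<\infty$. Differentiating $\log E[A_x^tA_y^{t'}]$ gives
$$NJ(x,y)=\int_0^1\!\!\int_0^1B_{t,t'}(w_x,w_y)\,dt\,dt',$$
where
$$B_{t,t'}(\chi,\chi')=\frac1N\mathrm{Cov}\Big(\sum_j\chi(x_j),\sum_j\chi'(x_j)\Big).$$
The covariance is taken under $P_{n-2,\,\Phi+(tw_x+t'w_y)/N}$, which is admissible. By induction its pair correlation satisfies (2.6); for $n=3$ there is no pair term. Thus, for $\chi,\chi'\ge0$,
$$|B_{t,t'}(\chi,\chi')|\le K\nu(\chi\chi')+2K^2\iint w\,\chi\otimes\chi'\,d\nu\,d\nu+K^2(1+C_1\Lambda)\nu(\chi)\nu(\chi').$$
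Split $w_x=w_x\wedge L+(w_x-L)_+$, and likewise $w_y$. Use (2.4) for the term with two bounded parts, and the last inequality for the others. We get
$$N|J|\le2L^2+K\,w\star w+2K^2\,w\star w\star w+2K^2(1+C_1\Lambda)\,a\,\omega(L).$$
By (A1) and (A2), the two middle terms sum to at most $w/2+C_2$, with $C_2$ independent of $L$ and $\Lambda$. Choose $L$ so that $2K^2C_1a\,\omega(L)\le1/2$. Then choose $\Lambda$ large, and finally $N_0$. This closes the induction, and gives $q\le\delta:=C_1\Lambda/N$.

**Step 3: two particles.** Since $q\le\delta$, we can write $(1+\delta)\rho\otimes\rho=\pi+\delta\pi'$, where $\pi'$ is a probability measure with both marginals equal to $\rho$.

Let $G$ be a probability measure with marginals $f_1\rho$ and $f_2\rho$, and put $H_i=\mathrm{Ent}_\rho f_i$. The variational formula for entropy gives
$$H(G|\pi)\ge H_1+H_2-\log\pi(f_1\otimes f_2).\tag{2.7}$$
Using $1-t\le2-2\sqrt t$ and $\rho((\sqrt{f_i}-1)^2)\le H_i$, we find
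$$\pi(f_1\otimes f_2)-1=\delta\big(1-\pi'(f_1\otimes f_2)\big)\le\delta\int\big(\sqrt{f_1(x)}-\sqrt{f_2(y)}\big)^2d\pi'\le2\delta(H_1+H_2).$$
Therefore $H(G|\pi)\ge(1-2\delta)(H_1+H_2)$.

**Step 4: all particles.** Let $h_k$ be the average of $H(F^S|P^S)$ over sets $S$ of $k$ labels, and put $\Delta_k=h_k-h_{k-1}\ge0$. The chain rule gives
$$\sum_k\Delta_k=\mathrm{Ent}_Pf,\qquad N\Delta_1=\sum_iH(F^i|P^i),\qquad N\Delta_N=\sum_iE\,\mathrm{Ent}_if .$$
Apply Step 3 to the conditional laws of $(x_i,x_j)$ given $x_S$, where $|S|=k$ and $i,j\notin S$. Average over $x_S\sim F^S$ and over $S,i,j$. This yields
$$\Delta_{k+2}+\Delta_{k+1}\ge2(1-2\delta)\Delta_{k+1},$$
that is, $\Delta_{k+2}\ge(1-4\delta)\Delta_{k+1}$. Since $(1-4\delta)^N\ge c$, we obtain (2.2).

For arbitrary $N$, Jensen's inequality gives $\rho\ge e^{-Ka}e^{-\Phi}\nu$. Also $\pi\le K^2(e^{-\Phi}\nu)^{\otimes2}$, so $q\le C$. Using (2.7) directly gives $\Delta_{k+2}\ge\Delta_{k+1}-C$, which proves (2.3). ∎

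Linearizing (2.2) around $f=1$ gives, for $N\ge N_0$,
$$\mathrm{Var}_Pf\le C\sum_iE\,\mathrm{Var}_if.\tag{2.8}$$

### 2.2 Proof of Theorem 2

Write $\langle x\rangle=(1+|x|^2)^{1/2}$. Put $\ell(x)=\log\langle x\rangle$ if $s=0$, and $\ell=0$ otherwise. For any $c_0\ge\|W\|_\infty$ set
$$\nu\propto e^{-V+\beta\ell}dx,\qquad w=\mathcal K(x,y)+\beta\ell(x)+\beta\ell(y)+c_0,\qquad\Phi=\beta\ell/N.\tag{2.9}$$
Then $P_N=P_{N,\Phi}$. We have $w\ge0$, using $|x-y|\le\langle x\rangle\langle y\rangle$ when $s=0$. The density of $\nu$ lies between $ce^{-C|x|^2}$ and $Ce^{-c|x|^2}$.

If $s=0$, the inequality $\langle x\rangle\le\langle y\rangle+|x-y|$ gives
$$w(x,y)\le C+\beta\log\big(\langle y\rangle+\langle y\rangle^2/|x-y|\big).\tag{2.10}$$
Hence $\sup_x\nu(w_x^2)<\infty$, which implies (A1) and (A2).

If $s>0$, then $\sup_x\nu(w_x^t)<\infty$ for $1<t<d/s$, which implies (A1). For (A2), note that one of $|z-x|,|z-y|$ is at least $|x-y|/2$. Separating the points $z$ within distance $r$ of $\{x,y\}$ gives
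$$\int g(x-z)g(z-y)\,\nu(dz)\le Cr^{d-s}g(x-y)+Cr^{-2s},$$
and we take $r$ small.

Finally, $g$ is positive semidefinite on densities of total mass zero. So (A3) holds when $W_-=0$. Choose $a$ large enough for admissibility and apply Proposition 4. ∎

## 3. From conditional entropies to the Dirichlet form

**Proposition 5.** *Let $0\le s\le d-2$, assume (V), and let $W\in C_b^2$ be symmetric. For every $N\ge2$ and $f\in C_b^1$,*
$$\sum_iE\,\mathrm{Ent}_i(f^2)\le C\,E|\nabla f|^2$$
*under $P_N$. The constant depends only on $d,s,\beta$, $\|W\|_{C^2_b}$ and the bounds in (V).*

We use the representation (2.9) and the notation
$$u_i=f-E_if,\quad G_i=\nabla_i\mathcal H,\quad D_i=E|\nabla_if|^2,\quad D=\sum_iD_i,$$
together with $r_{ij}=|x_i-x_j|$ and $\epsilon=N^{-1/d}$.

The integrations by parts below are justified by deleting balls of radius $r\to0$ around the other particles. If $s>0$, the density vanishes there to infinite order. If $s=0$, the boundary terms are $O(r^{d-2+\beta/N})$.

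### 3.1 One particle

Let $\mathcal M$ be the class of probability measures
$$\sigma=e^{-\Psi}dx\ \propto\ \exp\Big(-\Phi-\frac1N\sum_{l\le n}w(\cdot,y_l)\Big)\nu,\qquad n\le N-1 .$$
It contains the one-particle conditional laws, for which $\nabla\Psi=G_i$. Every $\sigma\in\mathcal M$ satisfies $\sigma\le K\nu$. Away from the points $y_l$,
$$\Delta\Psi\le C-\frac{\beta(d-2-s)}N\sum_l|x-y_l|^{-s-2}\le C.\tag{3.1}$$
Let $v$ be bounded and Lipschitz, and put $\varphi=ve^{-\Psi/2}$. Integration by parts gives
$$\int|\nabla\varphi|^2dx+\tfrac14\sigma(v^2|\nabla\Psi|^2)=\sigma(|\nabla v|^2)+\tfrac12\sigma(v^2\Delta\Psi)\le C\sigma(|\nabla v|^2+v^2).\tag{3.2}$$
Since $\sigma$ has bounded density, approximation also gives
$$\sigma(v^2|\nabla\Psi|^2)\le C\|v\|_{H^1(dx)}^2\qquad\text{for all }v\in H^1(dx).\tag{3.3}$$

**Lemma 6.** *$\mathrm{Var}_\sigma v\le C\sigma(|\nabla v|^2)$, uniformly over $\sigma\in\mathcal M$.*

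*Proof.* Subtract a constant so that $0$ is a median of $v$ for Lebesgue measure on $B_1$. Normalize $\sigma(v^2)=1$. It suffices to bound $\eta=\sigma(|\nabla v|^2)$ from below, so assume $\eta\le1$.

By (3.2) and the Sobolev inequality, $\int_A\varphi^2\le C|A|^{1/d}$ for every measurable set $A$. Moreover $|\nabla\Psi-\nabla V|\le C+R$, where
$$R(x)=\frac\beta N\sum_l|x-y_l|^{-s-1}1_{|x-y_l|<1},\qquad\|R\|_{L^1(dx)}\le C.$$
For large $L$, it follows that $|\nabla\Psi|\ge cL$ on $B_L^c$, outside a set of measure $C/L$. By (3.2),
$$\int_{B_L^c}\varphi^2\le CL^{-2}+CL^{-1/d}.$$
Fix $L$ so that this is at most $1/4$. The set $A=B_L\cap\{|v|>1/2\}$ then has $\int_A\varphi^2\ge1/2$, so $|A|\ge c$.

The function $\Psi$ is uniformly bounded in $W^{1,1}(B_L)$. Let $\zeta$ be a Lipschitz cutoff equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
$$\tau=\max(-1,\min(2v,1))\,\zeta(\Psi/\Lambda).$$
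This function also has median $0$ on $B_1$. The $L^1$ Poincaré inequality on $B_L$ gives
$$c-C/\Lambda\le\|\tau\|_{L^1(B_L)}\le C\|\nabla\tau\|_{L^1(B_L)}\le Ce^{\Lambda}\sqrt\eta+C/\Lambda .$$
Taking $\Lambda$ large bounds $\eta$ from below. ∎

Lemma 6 and (3.2) imply
$$E\big[u_i^2(1+|G_i|^2)\big]\le CD_i.\tag{3.4}$$

### 3.2 Exchanging two particles

**Lemma 7.** *Let $j\ne k$. For every symmetric kernel $\kappa\ge0$,*
$$E\big[(u_j-u_k)^2\kappa(x_j,x_k)\big]\le C\sup_x\nu(\kappa_x)\,(D_j+D_k).\tag{3.5}$$
*In addition,*
$$E\big[(u_j-u_k)^2|G_k|^21_{r_{jk}<\epsilon}\big]\le\frac CN(D_j+D_k).\tag{3.6}$$

*Proof.* Freeze all particles except $x=x_j$ and $y=x_k$. Their conditional law is $Q\propto e^{-\phi}\sigma\otimes\sigma$, where $\phi=w/N$ and $\sigma=e^{-\Psi}dx\in\mathcal M$. By Jensen's inequality, $c\le\sigma(e^{-\phi(x,\cdot)})\le1$. Hence $Q\le Ce^{-\phi}\sigma\otimes\sigma$, and the marginals of $Q$ are comparable to $\sigma$.

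We have $|\nabla\phi|\le CN^{-1}(1+|x-y|^{-s-1})$ and $\phi\ge\beta g/N$. Since $s\le d-2$ and $g'(r)=-r^{-s-1}$,
$$\sup_x\int|\nabla\phi|^2e^{-\phi}\sigma(dy)\le\frac C{N^2}\Big(1+\int_0^1r^{-s-1}e^{-\beta g(r)/N}dr\Big)\le\frac CN.\tag{3.7}$$

The key observation is that
$$u_j-u_k=E_kf-E_jf=\alpha(x)-\gamma(y)$$
is a difference of functions of one variable. Subtract a common constant so that $\sigma(\alpha)=0$. Put $\mathcal D=Q(|\nabla_jf|^2+|\nabla_kf|^2)$, and note that
$$\nabla\alpha=E_k\nabla_jf-E_k[u_k\nabla_x\phi].$$
Cauchy–Schwarz, (3.7) and Lemma 6 give $\sigma(|\nabla\alpha|^2)\le C\mathcal D$, and the same holds for $\gamma$. Lemma 6 and the identity $\gamma=\alpha-u_j+u_k$ then give
$$\sigma(\alpha^2+\gamma^2+|\nabla\alpha|^2+|\nabla\gamma|^2)\le C\mathcal D.\tag{3.8}$$
Now use $(u_j-u_k)^2\le2\alpha(x)^2+2\gamma(y)^2$, and in each term integrate $\kappa$ over the other variable. Averaging over the frozen particles proves (3.5).

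For (3.6), write $G_k=\nabla\Psi(y)+\nabla_y\phi$. There are three contributions.

- The terms containing $\nabla_y\phi$ are at most $C\mathcal D/N$, by (3.7) and (3.8).
- The term $\gamma(y)^2|\nabla\Psi(y)|^2$ contributes at most $C\epsilon^d\mathcal D$. This follows by integrating first in $x$ and then using (3.2).
- For the term $\alpha(x)^2|\nabla\Psi(y)|^2$, put $\varphi=\alpha e^{-\Psi/2}$. Apply (3.3) to the translates of $\varphi$, and then (3.2):
$$\int_{|z|<\epsilon}\int\varphi(y+z)^2|\nabla\Psi(y)|^2\sigma(dy)\,dz\le C\epsilon^d\|\varphi\|^2_{H^1(dx)}\le C\epsilon^d\mathcal D .$$

Since $\epsilon^d=1/N$, this proves (3.6). ∎

### 3.3 The force estimate

**Lemma 8.** $\displaystyle\mathcal T:=\frac1N\sum_{i\ne k}E\big[u_i^2\,r_{ik}^{-s-1}\big]\le CD.$

*Proof.* If $s<d-2$, the identity in (3.2) gives $\sigma(-v^2\Delta\Psi)\le2\sigma(|\nabla v|^2)$. The lemma then follows from (3.1), (3.4) and $r^{-s-1}\le1+r^{-s-2}$. From now on let $s=d-2$.

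**Reduction to nearest neighbours.** Put $b_k=\min_{i\ne k}r_{ik}$. Label each pair so that $b_k\le b_i$, and use $u_i^2+u_k^2\le3u_k^2+2(u_i-u_k)^2$. By (3.5) with $\kappa=|x-y|^{1-d}$,
$$\mathcal T\le CD+\frac3N\sum_kE\Big[u_k^2\sum_{i\ne k:\ b_i\ge b_k}r_{ik}^{1-d}\Big].$$
The points in the inner sum, together with $x_k$, are $b_k$-separated. So the $n$-th closest of them to $x_k$ is at distance at least $cb_kn^{1/d}$. The inner sum is therefore at most $Cb_k^{1-d}N^{1/d}$, and
$$\mathcal T\le CD+C\sum_kE\big[u_k^2(\epsilon/b_k)^{d-1}\big].$$

For $j\ne k$ define
$$\varrho_{jk}=\min\big(\epsilon,\min_{l\ne j,k}r_{lk}\big),\qquad I_{jk}=1_{r_{jk}<\varrho_{jk}}.$$
Thus $I_{jk}=1$ when $j$ is the nearest neighbour of $k$ and $r_{jk}<\epsilon$. Clearly $\sum_jI_{jk}\le1$. Also $\sum_kI_{jk}\le C_d$, because two particles with nearest neighbour $j$ subtend an angle of at least $\pi/3$ at $x_j$.

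Almost surely, $(\epsilon/b_k)^{d-1}\le1+\sum_jI_{jk}(\epsilon/r_{jk})^{d-1}$. The kernel $(\epsilon/r)^{d-1}1_{r<\epsilon}$ has integral $C/N$, so (3.5) lets us replace $u_k$ by $u_j$:
$$\mathcal T\le CD+C\sum_{j\ne k}E\big[u_j^2I_{jk}(\epsilon/r_{jk})^{d-1}\big].\tag{3.9}$$

**Integration by parts.** The radius $\varrho=\varrho_{jk}$ does not depend on $x_j$. Write $z=x_j-x_k$, $r=|z|$ and $e=z/r$. On $0<r<\varrho$ define the matrix field
$$\mathsf A(z)=\Big(1-\frac r\varrho\Big)\mathrm{Id}-\frac r{(d-1)\varrho}(\mathrm{Id}-e\otimes e).$$
We have $\nabla^2g=r^{-d}(d\,e\otimes e-\mathrm{Id})$. Direct computation gives
$$\|\mathsf A\|\le1,\qquad\operatorname{div}\mathsf A=0,\qquad \mathsf Ae=0\ \text{ on }r=\varrho,\qquad\mathsf A:\nabla^2g=r^{1-d}/\varrho .$$
Since $\nabla_jG_k=-\frac\beta N\nabla^2g(z)+O(1/N)$ and $1/(N\varrho)\ge\epsilon^{d-1}$, it follows that
$$-\operatorname{div}_{x_j}(\mathsf AG_k)\ge\beta(\epsilon/r)^{d-1}-C.$$
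Multiply by $u_j^2e^{-\mathcal H}$ and integrate in $x_j$ over $r<\varrho$. There is no boundary term at $r=\varrho$. Using $\nabla_ju_j=\nabla_jf$, we get
$$\begin{aligned}E\big[u_j^2I_{jk}(\epsilon/r_{jk})^{d-1}\big]&\le CE\big[I_{jk}\big(u_j^2+|2u_j\nabla_jf-u_j^2G_j|\,|G_k|\big)\big]\\&\le CE\big[I_{jk}\big(|\nabla_jf|^2+u_j^2+u_j^2|G_j|^2+u_k^2|G_k|^2+(u_j-u_k)^2|G_k|^2\big)\big].\end{aligned}$$
Sum over $j\ne k$. The first four terms total at most $CD$, by (3.4) and the bounded row and column sums of $(I_{jk})$. The last totals at most $CD$ by (3.6). With (3.9), this proves the lemma. ∎

### 3.4 Proof of Proposition 5

We first control the confinement. Integration by parts gives
$$E[u_i^2(x_i\cdot G_i-d)]=2E[u_i\,x_i\cdot\nabla_if].$$
Sum over $i$. Using (V), Young's inequality, (3.4) and the oddness of $\nabla g$, we obtain
$$\sum_iE[u_i^2|x_i|^2]\le CD+\frac CN\sum_{i<k}E\big[|u_i^2x_i-u_k^2x_k|\,r_{ik}^{-s-1}\big].$$
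If $|x_k|\le|x_i|$, write $u_i^2x_i-u_k^2x_k=u_i^2(x_i-x_k)+(u_i^2-u_k^2)x_k$. Otherwise exchange the roles of $i$ and $k$. In both cases
$$|u_i^2x_i-u_k^2x_k|\le(u_i^2+u_k^2)(1+r_{ik})+(u_i-u_k)^2\min(|x_i|,|x_k|)^2 .$$
The first term is controlled by Lemma 8 and (3.4), since $r^{-s}\le1+r^{-s-1}$. The second is controlled by (3.5), since $\sup_x\int|y|^2|x-y|^{-s-1}\nu(dy)<\infty$. Thus
$$\sum_iE[u_i^2|x_i|^2]\le CD.\tag{3.10}$$

Let $e^{-\Psi}$ be the conditional density of $x_i$, and put $\varphi=u_ie^{-\Psi/2}$. The Euclidean LSI gives $\int\varphi^2\log(\varphi^2/\|\varphi\|_2^2)\le\int|\nabla\varphi|^2$. Combining it with Rothaus' lemma and (3.2), we get
$$\mathrm{Ent}_i(f^2)\le CE_i\big[|\nabla_if|^2+u_i^2\big]+E_i[u_i^2\Psi].$$
By (V), and by (2.10) and the symmetry of $w$ when $s=0$,
$$\Psi(x_i)\le C(1+|x_i|^2)+\frac CN\sum_{k\ne i}r_{ik}^{-s-1}.$$
Take expectations, sum over $i$, and apply (3.4), (3.10) and Lemma 8. ∎

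### 3.5 Proof of Theorem 1(1)

For $N\ge N_0$, combine Theorem 2 with Proposition 5.

For each fixed $N\ge2$ and any $W$ satisfying (W), inequality (2.3) holds, since its proof does not use (A3). With Proposition 5 it gives a defective LSI, that is, an LSI with an additional term $C_NP_N(f^2)$. The Dirichlet form is irreducible, because the set of collision-free configurations is connected when $d\ge2$. For an irreducible conservative symmetric Dirichlet form on a probability space, a defective LSI implies an LSI [Mi, W]. Hence
$$C_{LS}(P_N)<\infty\quad\text{for every }N\ge2,\tag{3.11}$$
which covers the remaining values of $N$. ∎

## 4. The sharp criterion

### 4.1 Reduction to finitely many modes

Let $(\lambda_\alpha,e_\alpha)$ be the eigenpairs of the compact operator $W_-$ on $L^2(\nu)$, in decreasing order. Put $\psi=(\sqrt{\lambda_\alpha}\,e_\alpha)_{\alpha\le p}$. The eigenvalue equation shows that $\psi\in C_b^2(\mathbb R^d;\mathbb R^p)$. The continuous kernel $W_-(x,y)-\psi(x)\cdot\psi(y)$ is positive semidefinite, so it is nonnegative on the diagonal. Hence $|\psi|\le\Theta:=\|W_-\|_\infty^{1/2}$, whatever $p$ is.

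From now on, $w$ is the kernel (2.9) for the smooth interaction $W+\psi(x)\cdot\psi(y)$, with $c_0=\|W\|_\infty+\Theta^2$. For $h$ in the ball $\mathbb B=\{|h|\le\Theta+1\}\subset\mathbb R^p$, put
$$Q^h=P_{N,\Phi},\qquad\Phi=\beta\ell/N+\Theta(\Theta+1)-h\cdot\psi .$$
One constant $a$, independent of $p$ and $h$, ensures (A1) and admissibility. We then choose $p$ so that $\lambda_{p+1}\le1/(4K)$, which gives (A3). Condition (A2) holds as before. Propositions 4 and 5 yield
$$C_{LS}(Q^h)\le C\qquad(h\in\mathbb B,\ N\ge N_0).\tag{4.1}$$

Let $m=\frac1N\sum_i\psi(x_i)$. The map $\sqrt N\,m$ is Lipschitz, uniformly in $N$. The probability measure
$$\widetilde P\propto e^{N|m-h|^2/2}\,Q^h\tag{4.2}$$
does not depend on $h$, and $P_N\propto\exp(-\frac1{2N}\sum_i|\psi(x_i)|^2)\widetilde P$. By Holley–Stroock, it suffices to study $\widetilde P$.

Set $M_N(h)=Q^h(m)$. Its Jacobian is $M_N'(h)=N\,\mathrm{Cov}_{Q^h}(m)$. Write $w\mu=\int w(\cdot,y)\mu(dy)$.

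**Lemma 9.** *For each $h\in\mathbb B$ there is a unique probability measure $\mu^h\propto e^{h\cdot\psi-w\mu^h}\nu$. If $h_N\to h$, the one-particle marginal of $Q^{h_N}$ converges to $\mu^h$ in total variation. Moreover $M_N\to M$ in $C^1(\mathbb B)$, where*
$$M(h)=\mu^h(\psi),\qquad M'(h)_{\alpha\gamma}=\mathrm{Cov}_{\mu^h}(\mathcal L_h^{-1}\psi_\alpha,\psi_\gamma).$$
*Here $\mathcal L_h\chi(y)=\chi(y)+\mathrm{Cov}_{\mu^h}(\chi,w_y)$ acts on $L^2(\mu^h)$ modulo constants.*

*Proof.* **Uniqueness.** Every solution has density between $c$ and $K$ with respect to $\nu$. If $f_1,f_2$ are two such densities and $\chi=f_1-f_2$, then (A3) gives
$$K^{-1}\nu(\chi^2)\le\nu\big(\chi\log(f_1/f_2)\big)=-\iint w\,\chi\otimes\chi\,d\nu\,d\nu\le(4K)^{-1}\nu(\chi^2).$$
So $\chi=0$. Conditions (A1) and (A3) also show that $\mathcal L_h$ is bounded, self-adjoint and at least $3/4$ for the covariance inner product.

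**Marginals.** Let $h_N\to h$ and work under $Q^{h_N}$. Along a subsequence, the $\nu$-densities of the marginals $\rho_N$ converge weakly-$*$ to the density of a probability measure $\mu$. Put $U(x)=\frac1N\sum_{j\ge2}w(x,x_j)$. By truncation, (A1) and (2.4), $U(x)\to w\mu(x)$ in mean for every $x$.

The conditional law of $x_1$ is $\Gamma\propto e^{-\Phi-U}\nu$. By bounded convergence, it tends in expected total variation to the normalization of $e^{h\cdot\psi-w\mu}\nu$. Since $\rho_N=E\Gamma$, the measure $\mu$ solves the equation for $\mu^h$. Uniqueness gives convergence of the whole sequence.

**Derivatives.** Put $S=\sum_j\psi_\gamma(x_j)$ and $c_N(\chi)=\mathrm{Cov}(\chi(x_1),S)$. Then $M_N'(h_N)_{\alpha\gamma}=c_N(\psi_\alpha)$. Exchangeability and (2.4) give $|c_N(\chi)|\le C\|\chi\|_{L^2(\mu)}$.

For bounded $\chi$, let $\tilde\chi(y)=\mathrm{Cov}_\mu(\chi,w_y)$ and $X=\Gamma(\chi)+\frac1N\sum_j\tilde\chi(x_j)$. Conditioning on $x_2,\dots,x_N$ gives
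$$c_N(\chi+\tilde\chi)=E\,\mathrm{Cov}_\Gamma(\chi,\psi_\gamma)+\mathrm{Cov}(X,S).\tag{4.3}$$
We claim that $\mathrm{Var}X=o(1/N)$. For $j\ge2$, let $\Gamma'$ be $\Gamma$ with the term $j$ deleted from $U$. It does not depend on $x_j$, and $\|\Gamma'-\Gamma\|_{TV}\le C/N$. Also
$$N\big(\Gamma(\chi)-\Gamma'(\chi)\big)=-\frac{\mathrm{Cov}_{\Gamma'}(\chi,\hat w_{x_j})}{1-\Gamma'(\hat w_{x_j})/N}.$$
By (2.1), for every $L$ the right side differs from $-\tilde\chi(x_j)$ by at most
$$C\big(L\|\Gamma'-\mu\|_{TV}+\omega(L)\big)+o(1).$$
Hence $E\,\mathrm{Var}_jX=o(N^{-2})$, uniformly in $j\ge2$. Since $E\,\mathrm{Var}_1X=O(N^{-2})$, the claim follows from (2.8).

As $\mathrm{Var}S\le CN$, identity (4.3) shows that $c_N(\mathcal L_h\chi)\to\mathrm{Cov}_\mu(\chi,\psi_\gamma)$. By density this holds for all $\chi\in L^2(\mu)$, and we take $\chi=\mathcal L_h^{-1}\psi_\alpha$. The sequence $h_N\to h$ was arbitrary, so $M_N$ and $M_N'$ converge uniformly on $\mathbb B$. ∎

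The stationary states are exactly the measures $\mu^h$ with $M(h)=h$. At least one exists by Brouwer's theorem, and all fixed points satisfy $|h|\le\Theta$.

At a stationary state, nondegeneracy means injectivity of
$$\chi\mapsto\mathcal L_h\chi-\psi\cdot\mathrm{Cov}_{\mu^h}(\psi,\chi)$$
on $L^2(\mu^h)$ modulo constants. By Lemma 9 this is equivalent to invertibility of $\mathrm{Id}-M'(h)$. The condition in Theorem 1(2) is therefore equivalent to

$(*)$ $M$ has a unique fixed point $h_*$, and $\mathrm{Id}-M'(h_*)$ is invertible.

### 4.2 Sufficiency

Assume $(*)$, and let $h_N$ be a fixed point of $M_N$. By $C^1$ convergence, $h_N\to h_*$, and for large $N$
$$|h-M_N(h)|\ge c|h-h_N|\qquad(h\in\mathbb B).\tag{4.4}$$
Put $Y=\sqrt N(m-h_N)$. We first prove
$$\widetilde P(f^2|Y|^2)\le C\widetilde P(|\nabla f|^2+f^2).\tag{4.5}$$

Suppose that $f\not\equiv0$ is supported in $\{|Y-z|\le1\}$. Then $h=h_N+z/\sqrt N$ belongs to $\mathbb B$. On the support of $f$, (4.2) shows that $d\widetilde P/dQ^h$ varies by a factor of at most $e^{1/2}$. On the same set, (4.4) gives $\sqrt N|m-M_N(h)|\ge c|Y|-C$. So (4.5) for this $f$ follows from (4.1) and (1.2) under $Q^h$.

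For general $f$, take a smooth $\eta$ supported in the unit ball of $\mathbb R^p$ with $\int\eta^2=1$. Apply the previous case to $f\,\eta(Y-z)$ and integrate over $z$. This proves (4.5).

Write $Q=Q^{h_N}$ and $\widetilde P=Z^{-1}e^{|Y|^2/2}Q$. Taking $f=1$ in (4.5) gives $\widetilde P(|Y|\le C)\ge1/2$. Hence $1\le Z\le C$. Apply the LSI for $Q$ to $Z^{-1/2}fe^{|Y|^2/4}$ and use (4.5). We obtain
$$\mathrm{Ent}_{\widetilde P}(f^2)\le C\widetilde P(|\nabla f|^2+f^2).\tag{4.6}$$

It remains to prove a Poincaré inequality. Let $\zeta$ be a smooth cutoff equal to $1$ on $\{|Y|\le L\}$ and to $0$ on $\{|Y|\ge2L\}$, with $|\nabla\zeta|\le C/L$. Subtract a constant from $f$ so that $Q(f\zeta)=0$. The Poincaré inequality for $Q$ gives
$$\begin{aligned}\widetilde P(f^21_{|Y|\le L})&\le CZ^{-1}e^{L^2/2}\,Q\big(|\nabla f|^2+L^{-2}f^21_{|Y|\ge L}\big)\\&\le Ce^{L^2/2}\widetilde P(|\nabla f|^2)+CL^{-2}\widetilde P(f^2).\end{aligned}$$
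By (4.5),
$$\widetilde P(f^21_{|Y|>L})\le CL^{-2}\widetilde P(|\nabla f|^2+f^2).$$
Add these two bounds and fix $L$ large. This gives $\mathrm{Var}_{\widetilde P}f\le C\widetilde P(|\nabla f|^2)$.

Rothaus' lemma and (4.6) now give a uniform LSI for large $N$. The remaining values of $N$ are covered by (3.11).

### 4.3 Necessity

Suppose that $C_{LS}(\widetilde P)$ is bounded along a subsequence. We may assume that $\bar m_N=\widetilde P(m)$ converges to some $\bar m$ along it.

Fix $h\in\mathbb B$, and apply (1.2) under $\widetilde P$ to the map $\sqrt N\,m$ and to $f^2=dQ^h/d\widetilde P$. By (4.2), $|\nabla f|^2\le CN|m-h|^2f^2$. Therefore
$$Q^h(|m-\bar m_N|^2)\le CQ^h(|m-h|^2)+C/N .$$
Lemma 9 and (2.4) give $|M(h)-\bar m|\le C|M(h)-h|$ in the limit. Hence
$$|h-\bar m|\le C|h-M(h)|\qquad(h\in\mathbb B).$$
Every fixed point of $M$ thus equals $\bar m$. Letting $h\to\bar m$ shows that $\mathrm{Id}-M'(\bar m)$ is injective. This is $(*)$, and Theorem 1 is proved. ∎

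### 4.4 Proof of Corollary 3

The decay of $H(F_t|P_N)$, with $\lambda=4/\sup_NC_{LS}(P_N)$, is the standard consequence of the LSI.

For the other claims we may take $N$ large. Let $Q$ and $Y$ be as in Section 4.2. We have
$$\log(dP_N/dQ)\le|Y|^2/2+C,\qquad P_N(|Y|^2)\le C.$$
The first inequality in (1.2), applied under $P_N$, therefore gives $H(F_t|Q)\le CH(F_t|P_N)+C$.

The first inequality in (2.2) extends to unbounded densities by truncation. Together with exchangeability it yields
$$H(F_t^1|Q^1)\le C\big(H_0e^{-\lambda t}+N^{-1}\big).$$
By Lemma 9, $Q^1\to\mu_*$ in total variation. Pinsker's inequality gives the total variation bound. Joint lower semicontinuity of relative entropy gives the bound for $\mu_t$. ∎
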